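\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\FLP}{F_{\mathrm{LP}}}
\newcommand{\CLP}{C_{\mathrm{LP}}}

\title{Factor $3$ Is Optimal for Multi-Level Facility Location,\\ but Not in Euclidean Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximation threshold of metric multi-level facility location. In this problem every client must be routed through one open facility on each of $L$ levels. Aardal, Chudak, and Shmoys gave a $3$-approximation in 1999, and the best known hardness factor was $1.61$. We prove that for every fixed $L$ it is NP-hard to approximate the $L$-level problem within $3-14/L^{1/3}$. The 1999 algorithm is therefore optimal unless $\mathrm P=\mathrm{NP}$.

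The lower bound survives any constant-factor increase in the amount spent on facilities. This is in contrast with $k$-median and single-level facility location, where extra facilities drive the connection factor to $1$. The same construction shows that the integrality gap of the standard LP relaxation tends to $3$, and that the threshold is $3^p$ when a client pays the $p$-th power of its route length.

The proof uses Feige's hardness of maximum coverage as a black box. We show that products of his hard instances behave no better than a Poisson branching process, and we arrange these products so that the metric offers no useful shortcut.

Finally, we give a deterministic $2.97$-approximation in Euclidean space, for any dimension and any number of levels. Thus the Euclidean problem is strictly easier than the general one.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{$L$-level facility location} problem, we are given a set $C$ of clients, disjoint sets $F_1,\dots,F_L$ of facilities with opening costs $f_i\ge0$, and a metric $d$ on the clients and facilities. Distinct facilities may be colocated. A \emph{route} is a tuple $P=(i_1,\dots,i_L)\in F_1\times\dots\times F_L$, and its length for client $j$ is
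\[
 \len(j,P)=d(j,i_1)+\sum_{\ell=1}^{L-1}d(i_\ell,i_{\ell+1}).
\]
The task is to open a set $O$ of facilities and give each client a route consisting of open facilities. The goal is to minimize the \emph{opening cost} $\sum_{i\in O}f_i$ plus the \emph{connection cost}, which is the total length of the routes. The case $L=1$ is uncapacitated facility location (UFL). When $L$ is part of the input we speak of \emph{multi-level} facility location. In the \emph{$L$-level $k$-median} problem there are no opening costs, and at most $k_\ell$ facilities may be opened on level $\ell$.

Section~\ref{sec:previous} reviews earlier results and Section~\ref{sec:results} states ours. Section~\ref{sec:related} discusses the work on which our arguments draw, and Section~\ref{sec:overview} outlines the proofs.

\subsection{Previous results}\label{sec:previous}

An algorithm is a \emph{$(\lambda_f,\lambda_c)$-approximation} if its total cost is at most $\lambda_fF^*+\lambda_cC^*$ for every solution with opening cost $F^*$ and connection cost $C^*$.

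\paragraph{One level.}
Reductions from maximum coverage give hardness factors of about $1.463$ for UFL~\cite{GK99} and $1+2/e$ for $k$-median~\cite{JMS02}. For a long time the best algorithms stayed above these bounds; the ratio for UFL stood at $1.488$~\cite{Li13}. This changed in 2026. The iterative randomized rounding of~\cite{BGHLWW26} was refined by Byrka, Guo, Hu, Li, Shin, Vajanopath, Wan, and Wang~\cite{BGHLSVWW26} to break the factor $2$ for $k$-median, and a manuscript of OpenAI~\cite{OAI26} uses the same framework to reach $1+2/e+\varepsilon$. As noted in~\cite{BGHLSVWW26}, that rounding also meets the hardness bound for UFL; see also~\cite{HMM26}.

\paragraph{Euclidean metrics.}
Lee and Shin~\cite{LS25} improved the ratio for UFL in Euclidean space. The work~\cite{BGHLSVWW26} obtains $1.71955$ for Euclidean $k$-median and $1.4561$ for Euclidean UFL. Both ratios lie below the hardness bounds for general metrics.

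These results raise two questions for the rest of facility location. Which of the classical LP-rounding guarantees can be lowered toward the coverage bounds? And where is Euclidean space provably easier? We answer both for the multi-level problem.

\paragraph{Many levels.}
Aardal, Chudak, and Shmoys~\cite{ACS99} gave a $3$-approximation for any number of levels by rounding the standard LP relaxation. No better ratio independent of $L$ has been found since. Ageev, Ye, and Zhang~\cite{AYZ04} gave a combinatorial $3.27$-approximation, and Zhang~\cite{Zha06} obtained $1.77$ for two levels. Byrka and Rybicki~\cite{BR12} obtained a ratio below $3$ for every fixed $L$, which tends to $3$ as $L$ grows.

\paragraph{Hardness of approximation.}
Krishnaswamy and Sviridenko~\cite{KS16} showed that additional levels make the problem harder. Assuming $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$, they proved lower bounds of $1.539$ for two levels and $1.61$ for sufficiently many levels. To our knowledge, the gap between $1.61$ and $3$ has remained open.

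\subsection{Our results}\label{sec:results}

\begin{theorem}\label{thm:main}
For every fixed $L$, it is NP-hard to approximate metric $L$-level facility location within a factor of $3-14/L^{1/3}$. Consequently, unless $\mathrm P=\mathrm{NP}$, the best polynomial-time approximation ratio for multi-level facility location is exactly $3$.
\end{theorem}

The hard instances are shortest-path metrics of unweighted graphs, and all facilities on a level have the same cost. The Euclidean case behaves differently.

\begin{theorem}\label{thm:euclidean}
There is a deterministic polynomial-time $2.97$-approximation algorithm for Euclidean multi-level facility location. The dimension and the number of levels may be part of the input.
\end{theorem}

With one level, opening $\beta$ times as many facilities reduces the connection factor to $1+O(e^{-\beta})$. With many levels, no constant $\beta$ brings it below $3$.

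\begin{theorem}\label{thm:bicriteria}
For all $\beta\ge1$ and $\varepsilon>0$ there is a constant $L$ such that, unless $\mathrm P=\mathrm{NP}$:
\begin{enumerate}
\item[(a)] $L$-level facility location has no polynomial-time $(\beta,3-\varepsilon)$-approximation;
\item[(b)] $L$-level $k$-median has no polynomial-time $(3-\varepsilon)$-approximation, even if the algorithm may open $\beta k_\ell$ facilities on each level $\ell$.
\end{enumerate}
\end{theorem}

The constant in part (b) is the right one for large $\beta$: Corollary~\ref{cor:budget} gives the factor $3\beta/(\beta-1)$ with at most $\beta k_\ell$ facilities on level $\ell$ in expectation. The next result needs no complexity assumption.

\begin{theorem}\label{thm:gap}
The integrality gap of the standard LP relaxation with $L$ levels is at least $3-14/L^{1/3}$. Its supremum over $L$ is therefore exactly $3$.
\end{theorem}

Finally, we consider power costs, the multi-level counterpart of $k$-means and $(k,p)$-clustering.

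\begin{theorem}\label{thm:power}
Fix $p\ge1$ and $\varepsilon>0$, and let each client pay the $p$-th power of its route length. For every fixed $L$ there is a polynomial-time $(3^p+\varepsilon)$-approximation. For every sufficiently large fixed $L$, a $(3^p-\varepsilon)$-approximation is NP-hard.
\end{theorem}

We do not determine the threshold for small $L$ or the Euclidean threshold. We also do not improve the single-level Euclidean ratios of~\cite{BGHLSVWW26}.

\subsection{Further related work}\label{sec:related}

\paragraph{Group Steiner trees.}
The extinction of a critical branching process underlies the integrality gap of Halperin, Kortsarz, Krauthgamer, Srinivasan, and Wang~\cite{HKKSW07} for group Steiner tree. Halperin and Krauthgamer~\cite{HK03} turned this gap into a hardness result by a recursive composition. Our Lemma~\ref{lem:chain} follows their idea. We need a different statement, because a facility may be used although its ancestors are closed, and because we must show that almost every client fails. Copying a set system across levels is also the basis of the reduction in~\cite{KS16}.

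\paragraph{Rounding.}
Our Euclidean algorithm combines known tools: the clustering of~\cite{ACS99}, filtering at a random quantile~\cite{STA97}, and the $120^\circ$ argument of Nagarajan, Schieber, and Shachnai~\cite{NSS20} for Euclidean $k$-supplier.

\subsection{Overview of the techniques}\label{sec:overview}

\paragraph{Where the factor $3$ comes from.}
Consider a layered graph with unit edges, with the clients at height $0$ and level $\ell$ at height $\ell$. A route defines a walk from height $0$ to height $L$. Its length is $L$ plus twice the number of downward steps. To prove hardness $3-\varepsilon$, we must force almost every client to make almost $L$ downward steps.

In our instances the facilities form a tree, and each client is adjacent to the leaves of many branches. A walk that stays in the tree makes one downward step for every level on which its branch has no open facility. Hence \emph{almost all} facilities on \emph{every} branch of the client must be closed. A coverage instance by itself is far from achieving this, since it leaves only an $e^{-\beta}$ fraction of the clients uncovered.

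\paragraph{Products of coverage instances.}
We let a client be a sequence of $H$ elements and a facility be a sequence of at most $H$ sets. If the set system has an exact cover, one open facility per level suffices for each client, and these facilities lie on a single branch. Now suppose the set system is a no-instance of Feige's reduction. We show that the open facilities met by a random client are then no better placed than in a Poisson branching process. If the client meets $W$ open facilities in expectation, only $O(\sqrt W)$ of them lie on one branch (Lemma~\ref{lem:chain}). An affordable solution has $W=O(H)$, with a large constant, so only $O(\sqrt H)$ of the $H$ levels are served.

\paragraph{Removing the shortcuts.}
A product by itself has a serious shortcut. A client can step to one of its leaves, descend to another client that is well served, and follow that client's route. This costs only a constant number of extra steps.

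We therefore stack $M$ products, called \emph{blocks}. Each facility records the client's coordinates in all blocks above its own. A walk can then change its coordinates in a block only by climbing to that block and returning to the clients. If it climbs to height $h$ before returning, it pays $h$ downward steps, and it gains nothing in the blocks above $h$. The two kinds of downward steps together number almost $L$; we lose only the one block that contains height $h$ (Lemma~\ref{lem:walk}).

\paragraph{The Euclidean algorithm.}
In the hard instances the opening cost is a vanishing part of the optimum. This is necessary, since filtering achieves a ratio below $3$ in any metric when the opening cost is a constant part of the LP value. When it is a small part, we can afford to pay for each facility twice. Among three Euclidean clients that share a facility, two see it at an angle of at most $120^\circ$. This lowers the connection factor from $3$ to about $1+\sqrt3$. The better of the two roundings has ratio below $2.97$.

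\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces the LP relaxation and the hardness of coverage. Section~\ref{sec:chain} proves the branching estimate. Section~\ref{sec:construction} constructs and analyzes the instances, and Section~\ref{sec:lower} derives the lower bounds from them. Section~\ref{sec:rounding} contains the rounding algorithms and proves Theorem~\ref{thm:euclidean}. Section~\ref{sec:power} treats power costs.

\section{Preliminaries}\label{sec:prelim}

\paragraph{LP relaxation.}
The standard relaxation has a variable $y_i$ for each facility and a variable $x_{j,P}$ for each client and route:
\begin{equation}\label{lp}
\begin{gathered}
\min\ \sum_i f_iy_i+\sum_{j,P}\len(j,P)\,x_{j,P}\qquad\text{subject to}\\
\sum_Px_{j,P}=1\quad\forall j,\qquad
\sum_{P\ni i}x_{j,P}\le y_i\quad\forall i,j,\qquad x,y\ge0.
\end{gathered}
\end{equation}
We write $\FLP$ and $\CLP$ for the two sums in the objective. The variables of one client describe a unit flow through the levels with node capacities $y$. By solving the flow formulation and decomposing the flows, we obtain in polynomial time an optimal solution that uses polynomially many routes, even when $L$ is part of the input.

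\paragraph{Set systems.}
A \emph{$q$-system} is a pair $(U,\calS)$, where $\calS$ is a family of subsets of $U$, every set has size $|U|/q$, and every element lies in some set. An \emph{exact cover} is a subfamily that partitions $U$.

\begin{definition}
A $q$-system is \emph{$\eta$-Poisson} if every subfamily $\calA\subseteq\calS$ leaves at least an $e^{-|\calA|/q}-\eta$ fraction of $U$ uncovered.
\end{definition}

We use Feige's theorem in the form given by Feige, Lov\'asz, and Tetali.

\begin{theorem}[\cite{Fei98,FLT04}]\label{thm:feige}
For all $c_0>0$ and $\varepsilon>0$, given an integer $q$ and a $q$-system, it is NP-hard to distinguish between the following cases:
\begin{itemize}
\item the system has an exact cover;
\item for every $1\le t\le c_0q$, any $t$ sets cover at most a $1-(1-1/q)^t+\varepsilon$ fraction of $U$.
\end{itemize}
\end{theorem}

For $t\ge0$ and $q\ge2$, the bound $xe^{-x}\le1$ gives
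\begin{equation}\label{eq:shift}
e^{-t/q}-e^{-t/(q-1)}\le\frac1{q-1}\cdot\frac tq\,e^{-t/q}\le\frac1{q-1}.
\end{equation}

\begin{corollary}\label{cor:feige}
For every $\eta>0$, it is NP-hard to distinguish $q$-systems that have an exact cover from $q$-systems that are $\eta$-Poisson.
\end{corollary}
\begin{proof}
Assume $\eta<1/4$, and apply Theorem~\ref{thm:feige} with $c_0=\ln(1/\eta)$ and $\varepsilon=\eta/2$. Instances with $q<1+2/\eta$ can be decided by trying all $q$-tuples of sets, so we may assume $q\ge1+2/\eta$. Consider the second case. For $t\le c_0q$, any $t$ sets leave uncovered a fraction of at least
\[
(1-1/q)^t-\eta/2\ \ge\ e^{-t/(q-1)}-\eta/2\ \ge\ e^{-t/q}-\eta,
\]
by~\eqref{eq:shift}. For $t>c_0q$ we have $e^{-t/q}\le\eta$, and there is nothing to prove.
\end{proof}

The Poisson property extends to fractional choices of sets.

\begin{lemma}\label{lem:weighted}
Let $(U,\calS)$ be an $\eta$-Poisson $q$-system. Let $(S_c)_{c\in I}$ be finitely many sets from $\calS$, not necessarily distinct, and let $p_c\in[0,1]$. For a uniformly random $u\in U$,
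\[
\E_u\Bigl[\,\prod_{c:\,u\in S_c}(1-p_c)\Bigr]\ \ge\ \exp\Bigl(-\frac1q\sum_{c\in I}p_c\Bigr)-\eta.
\]
\end{lemma}
\begin{proof}
Select each index $c$ independently with probability $p_c$, and let $t$ be the number of selected indices. The left-hand side is the probability that $u$ lies in no selected set. This probability is at least $\E[e^{-t/q}]-\eta$, and Jensen's inequality completes the proof.
\end{proof}

\section{A Branching Estimate}\label{sec:chain}

Throughout this section, $(U,\calS)$ is an $\eta$-Poisson $q$-system. Consider a finite rooted forest whose nodes have depths in $\{1,\dots,H\}$, with the roots at depth $1$. Each node $v$ carries a set $S_v\in\calS$, and some nodes are \emph{marked}.

Draw $u_1,\dots,u_H$ independently and uniformly from $U$. A node $v$ is \emph{live} if $u_{\dep(w)}\in S_w$ for every node $w$ on the path from its root to $v$, including $v$. This happens with probability $q^{-\dep(v)}$. Hence the expected number of live marked nodes is
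\[
W:=\sum_{v\text{ marked}}q^{-\dep(v)}.
\]
The \emph{generation} of $v$ is the number of marked nodes on the path from its root to $v$, including $v$. Let $Z$ be the largest generation of a live node, or $0$ if no node is live.

\begin{lemma}[Chain lemma]\label{lem:chain}
For every integer $g\ge1$, we have $\Pr[Z\ge g]\le 2W/g^2+H\eta$. Consequently,
\[
\E[Z]\le2\sqrt{2W}+H^2\eta.
\]
\end{lemma}

We prove the lemma in two steps. Fix $g$. Call a marked node of generation $g$ a \emph{target}, and delete all proper descendants of targets. Then $Z\ge g$ if and only if some target is live. Add an unmarked, always live node $\rho$ of depth $0$ as the parent of all roots. From the leaves upward, define
\begin{equation}\label{eq:pv}
p_v:=\begin{cases}
1,&\text{if $v$ is a target},\\[2pt]
1-\exp\bigl(-\frac1q\sum_{c\text{ child of }v}p_c\bigr),&\text{otherwise}.
\end{cases}
\end{equation}
One may think of $p_v$ as the probability of reaching a target from $v$ in a Poisson branching process. The first step compares the actual process with this one.

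\begin{lemma}\label{lem:compare}
$\Pr[Z\ge g]\le p_\rho+H\eta$.
\end{lemma}
\begin{proof}
For $0\le r\le H$, set $X_r:=0$ if some target of depth at most $r$ is live. Otherwise let $X_r$ be the product of $1-p_v$ over the live nodes $v$ of depth $r$. Then $X_r$ depends only on $u_1,\dots,u_r$, and $X_0=1-p_\rho$. A node of depth $H$ that is not a target has $p_v=0$, so $X_H$ is the indicator of the event $Z<g$.

Fix $r<H$ and condition on $u_1,\dots,u_r$. If some target of depth at most $r$ is live, then $X_{r+1}=X_r=0$. Otherwise, let $I$ be the set of children of the live nodes of depth $r$. Since targets have $p_c=1$,
\[
X_{r+1}=\prod_{c\in I:\,u_{r+1}\in S_c}(1-p_c).
\]
By Lemma~\ref{lem:weighted}, the conditional expectation of $X_{r+1}$ is at least $\exp(-\frac1q\sum_{c\in I}p_c)-\eta$. By~\eqref{eq:pv}, this equals $X_r-\eta$. Thus $\E[X_{r+1}]\ge\E[X_r]-\eta$ for every $r<H$, and $\Pr[Z<g]\ge1-p_\rho-H\eta$.
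\end{proof}

The second step is deterministic.

\begin{lemma}\label{lem:ideal}
$p_\rho\le2W/g^2$.
\end{lemma}
\begin{proof}
For a node $v$ that is not a target, let $D(v)$ be the set of marked proper descendants of $v$ with no marked node strictly between them and $v$. Put
\[
b_v:=\sum_{w\in D(v)}q^{\dep(v)-\dep(w)}p_w.
\]
We claim that $\frac1q\sum_{c\text{ child of }v}p_c\le b_v$, and hence
\begin{equation}\label{eq:bv}
p_v\le1-e^{-b_v}\le b_v.
\end{equation}
Indeed, a marked child $c$ contributes exactly $p_c/q$ to $b_v$. The descendants of an unmarked child $c$ contribute $b_c/q$, which is at least $p_c/q$ by induction from the leaves.

For $1\le s\le g$, let $G_s$ be the set of marked nodes of generation $s$, and define
\[
w_s:=\sum_{v\in G_s}q^{-\dep(v)},\qquad
x_s:=\sum_{v\in G_s}q^{-\dep(v)}p_v.
\]
Then $\sum_sw_s\le W$, $x_g=w_g$, and $p_\rho\le b_\rho=x_1$. We may assume $x_1>0$. Then a target exists, so all $x_s$ and $w_s$ are positive.

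For $s<g$, the sets $D(v)$ with $v\in G_s$ partition $G_{s+1}$. Therefore $\sum_{v\in G_s}q^{-\dep(v)}b_v=x_{s+1}$. By~\eqref{eq:bv} and concavity,
\[
x_s\le w_s\bigl(1-e^{-x_{s+1}/w_s}\bigr)\le\frac{x_{s+1}}{1+x_{s+1}/(2w_s)},
\]
where the second inequality is $1-e^{-z}\le z/(1+z/2)$ for $z\ge0$. Equivalently, $1/x_s\ge1/x_{s+1}+1/(2w_s)$. Summing over $s$ and applying the Cauchy--Schwarz inequality gives
\[
\frac1{x_1}\ge\sum_{s=1}^g\frac1{2w_s}\ge\frac{g^2}{2W}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
The tail bound follows from Lemmas~\ref{lem:compare} and~\ref{lem:ideal}. Since $Z\le H$,
\[
\E[Z]=\sum_{g=1}^H\Pr[Z\ge g]\le\int_0^\infty\min\Bigl\{1,\frac{2W}{z^2}\Bigr\}\,dz+H^2\eta=2\sqrt{2W}+H^2\eta.\qedhere
\]
\end{proof}

\section{The Hard Instances}\label{sec:construction}

Fix a $q$-system $(U,\calS)$ and positive integers $M$ and $H$. The instance has $L:=MH$ levels.

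\subsection{Construction}

It is convenient to index facilities from the top. A facility of \emph{depth} $r\in\{1,\dots,L\}$ lies on level $L+1-r$, and we call this level its \emph{height}. Clients have height $0$. The depths are divided into $M$ \emph{blocks}: block $b$ consists of the depths $(b-1)H+1,\dots,bH$. For a depth $r$ in block $b$, let $\sigma(r):=(b-1)H$.

\paragraph{Clients and facilities.}
The clients are the sequences $j=(j_1,\dots,j_L)\in U^L$. A facility of depth $r$ is a tuple
\[
v=(S_1,\dots,S_r;\ u_1,\dots,u_{\sigma(r)}),
\]
where $S_1,\dots,S_r\in\calS$ and $u_t\in S_t$ for all $t\le\sigma(r)$. We call $(u_1,\dots,u_{\sigma(r)})$ the \emph{label} of $v$. Client $j$ is \emph{compatible} with $v$ if
\[
j_t\in S_t\quad\text{for all }t\le r,\qquad\text{and}\qquad j_t=u_t\quad\text{for all }t\le\sigma(r).
\]
This condition depends only on $j_1,\dots,j_r$. The number of clients compatible with $v$ is
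\[
n_v=|C|\cdot|U|^{-\sigma(r)}q^{-(r-\sigma(r))},
\]
which depends only on the depth of $v$.

\paragraph{The metric.}
For $r\ge2$, the \emph{parent} of $v$ is $(S_1,\dots,S_{r-1};\,u_1,\dots,u_{\sigma(r-1)})$. The parent of every facility of depth $1$ is an auxiliary root of height $L+1$. This defines a tree. A client that is compatible with a facility is also compatible with all facilities above it in the tree.

Let $G$ consist of this tree and an edge between each client and every facility of depth $L$ compatible with it. All edges have length $1$ and join consecutive heights. The graph is connected, and $d$ is its shortest-path metric restricted to the clients and facilities. For constant $M$ and $H$, the instance has polynomial size.

\paragraph{Load.}
The \emph{load} of a set $O$ of facilities is
\[
\Lambda(O):=\frac1{|C|}\sum_{v\in O}n_v.
\]
It is the expected number of facilities in $O$ compatible with a uniformly random client. Opening costs will be proportional to $n_v$, so the opening cost of $O$ will be proportional to its load.

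\subsection{Completeness}

\begin{lemma}\label{lem:complete}
If $(U,\calS)$ has an exact cover, then there is a set $O$ in which every client has a route of length $L$, and which contains exactly $|C|/n_v$ facilities on each level, where $v$ is any facility on that level. In particular, $\Lambda(O)=L$.
\end{lemma}
\begin{proof}
Open the facilities all of whose sets belong to the exact cover. Each client is compatible with exactly one open facility of each depth. These facilities form a path in the tree, and the client is adjacent to the lowest one. Counting compatible pairs on one level gives the number of open facilities there.
\end{proof}

\subsection{Soundness}

Fix any set $O$ of open facilities. For a client $j$ and a block $b$, let $Z_b(j)$ be the maximum, over all facilities $v$ of block $b$ compatible with $j$, of the number of open facilities of block $b$ among $v$ and its ancestors.

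\begin{lemma}[Walk lemma]\label{lem:walk}
Every route $P$ consisting of open facilities satisfies
\[
\len(j,P)\ge3L-2H-2\sum_{b=1}^MZ_b(j).
\]
\end{lemma}
\begin{proof}
Concatenate shortest paths in $G$ between consecutive points of the route. This gives a walk of length $\len(j,P)$ that starts at $j$, visits every facility of $P$, and ends at height $L$. If the walk makes $D$ downward steps, its length is $L+2D$. It suffices to show that $D\ge L-H-\sum_bZ_b(j)$.

Split the walk at its last visit to a client, say $j'$. Let $h$ be the largest height reached in the first part. This part ends at height $0$, so it makes at least $h$ downward steps. If $h\ge L$ we are done. Otherwise let $B:=\lfloor(L-h)/H\rfloor$. All facilities in blocks $1,\dots,B$ have height greater than $h$, and $BH>L-h-H$.

We claim that $j'$ and $j$ agree on their first $BH$ coordinates. The first part of the walk visits only clients and facilities of depth $r>BH$, and such facilities have $\sigma(r)\ge BH$. So each visited vertex determines a sequence in $U^{BH}$: the first $BH$ coordinates of a client, or the first $BH$ entries of a label. By the definitions of parent and compatibility, adjacent vertices determine the same sequence. This proves the claim.

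The second part of the walk moves from $j'$ to a facility $v_L$ of depth $L$ compatible with $j'$, and then stays in the tree. Let $v_r$ be the facility of depth $r$ on the path from $v_L$ to the root. It is compatible with $j'$. For $r\le BH$, it is also compatible with $j$, by the claim. Hence for each $b\le B$, at most $Z_b(j)$ of the facilities $v_r$ in block $b$ are open.

Consider a depth $r\le BH$ for which $v_r$ is closed, and let $i\ne v_r$ be the facility of $P$ of depth $r$. Its height exceeds $h$, so the walk visits it in the second part. Since $v_L$ is not in the subtree of $i$, the walk must step down to $i$ from the parent of $i$. These steps are distinct for distinct $r$. Therefore
\[
D\ge h+BH-\sum_{b\le B}Z_b(j)\ge L-H-\sum_{b=1}^MZ_b(j).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sound}
Suppose $(U,\calS)$ is $\eta$-Poisson. If $\Lambda(O)\le\beta L$, then in every solution that opens $O$ the average route length is at least
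\[
\Bigl(3-\frac2M-4\sqrt{\frac{2\beta}H}-2H\eta\Bigr)L.
\]
\end{lemma}
\begin{proof}
Let $j$ be a uniformly random client. Fix a block $b$ and condition on $j_1,\dots,j_{(b-1)H}$. The facilities of block $b$ whose label equals this prefix form a forest of depth $H$. Let each of them carry its last set $S_r$, and mark the open ones.

The coordinates of $j$ in block $b$ are independent and uniform. A facility of block $b$ is compatible with $j$ exactly when it belongs to this forest and is live with respect to these coordinates. Thus $Z_b(j)$ is the variable $Z$ of Lemma~\ref{lem:chain}, and $W$ is the conditional expected number of open facilities of block $b$ compatible with $j$.

Let $\Lambda_b$ be the load of the open facilities in block $b$. It is the average of $W$ over the prefix. By Lemma~\ref{lem:chain} and concavity, $\E[Z_b(j)]\le2\sqrt{2\Lambda_b}+H^2\eta$. Since $\sum_b\Lambda_b\le\beta L$ and $L=MH$,
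\[
\sum_{b=1}^M\E[Z_b(j)]\le2\sqrt{2M\beta L}+MH^2\eta=\Bigl(2\sqrt{\frac{2\beta}H}+H\eta\Bigr)L.
\]
The result follows from Lemma~\ref{lem:walk}.
\end{proof}

\section{Hardness and the Integrality Gap}\label{sec:lower}

Given a positive integer $M$, we choose
\begin{equation}\label{eq:params}
H:=M^2,\qquad L=M^3,\qquad\eta:=\frac1{2M^3},\qquad f_v:=\frac{n_v}M.
\end{equation}
A set $O$ of load $\beta L$ then has opening cost $(\beta/M)L|C|$. If the system is $\eta$-Poisson, Lemma~\ref{lem:sound} shows that the average route length is at least
\begin{equation}\label{eq:length}
\Bigl(3-\frac{3+4\sqrt{2\beta}}M\Bigr)L.
\end{equation}

\begin{lemma}\label{lem:gap}
With the parameters~\eqref{eq:params}, the following hold.
\begin{itemize}
\item If $(U,\calS)$ has an exact cover, some solution has opening cost $L|C|/M$ and connection cost $L|C|$.
\item If $(U,\calS)$ is $\eta$-Poisson, every solution has total cost at least $(3-11/M)L|C|$.
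\end{itemize}
\end{lemma}
\begin{proof}
The first statement follows from Lemma~\ref{lem:complete}. For the second, write the load of the solution as $\beta L$. By~\eqref{eq:length}, its total cost divided by $L|C|$ is at least
\[
3+\frac{\beta-4\sqrt{2\beta}-3}M=3+\frac{(\sqrt\beta-2\sqrt2)^2-11}M\ge3-\frac{11}M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $L$, let $M:=\lfloor L^{1/3}\rfloor$ and build the instance with $M^3$ levels from the system of Corollary~\ref{cor:feige}. If $M^3<L$, add $L-M^3$ levels on top, each a copy of the top level with the same locations and zero opening costs. This does not change the optimum. By Lemma~\ref{lem:gap}, the ratio between the two cases is at least
\begin{equation}\label{eq:ratio}
\frac{3-11/M}{1+1/M}=3-\frac{14}{M+1}>3-\frac{14}{L^{1/3}}.
\end{equation}
The matching upper bound is the $3$-approximation of~\cite{ACS99}.
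\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicriteria}]
For (a), take $M>(\beta+11)/\varepsilon$. If there is an exact cover, a $(\beta,3-\varepsilon)$-approximation returns a solution of cost at most $(\beta/M+3-\varepsilon)L|C|<(3-11/M)L|C|$. By Lemma~\ref{lem:gap}, it distinguishes the two cases of Corollary~\ref{cor:feige}.

For (b), take $M>(3+4\sqrt{2\beta})/\varepsilon$ and set $k_\ell:=|C|/n_v$, where $v$ is any facility on level $\ell$. If there is an exact cover, Lemma~\ref{lem:complete} gives connection cost $L|C|$ within these budgets. A solution with at most $\beta k_\ell$ facilities on each level has load at most $\beta L$. If the system is $\eta$-Poisson, its connection cost exceeds $(3-\varepsilon)L|C|$ by~\eqref{eq:length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $M:=\lfloor L^{1/3}\rfloor$. As above, it suffices to treat $L=M^3$. Choose integers $s\ge1$ and $q\ge2$ with $1/s+1/(q-1)\le\eta$. Let $U$ consist of the $s$-element subsets of $\{1,\dots,qs\}$. For each $a\in\{1,\dots,qs\}$, let $\calS$ contain the set $\{u\in U:a\in u\}$. This is a $q$-system in which every element lies in exactly $s$ sets.

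We check that it is $\eta$-Poisson. Consider $t$ sets and put $z:=t/(q-1)$. If $z\le s$, the uncovered fraction is
\[
\prod_{i=0}^{s-1}\Bigl(1-\frac t{qs-i}\Bigr)\ge\Bigl(1-\frac zs\Bigr)^s\ge e^{-z}\Bigl(1-\frac{z^2}s\Bigr)\ge e^{-z}-\frac1s.
\]
If $z>s$, the last expression is negative and the same lower bound is trivial. By~\eqref{eq:shift}, the uncovered fraction is at least $e^{-t/q}-\eta$. Hence every integral solution costs at least $(3-11/M)L|C|$.

Each client is compatible with exactly $s^r$ facilities of depth $r$. Let it use each of its $s^L$ compatible branches with weight $s^{-L}$, and set $y_v:=s^{-r}$ for every facility $v$ of depth $r$. This is feasible for~\eqref{lp}. Its connection cost is $L|C|$, and its opening cost is $\frac1M\sum_vn_vy_v=L|C|/M$. The lower bound follows from~\eqref{eq:ratio}. The gap is at most $3$ by~\cite{ACS99}.
\end{proof}

\section{Rounding in General and Euclidean Metrics}\label{sec:rounding}

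Fix an optimal solution $(x,y)$ of~\eqref{lp}. For each client $j$, lay out its routes along $(0,1]$ in nondecreasing order of length, giving route $P$ a half-open interval of size $x_{j,P}$. Let $h_j(t)$ be the length of the route at position $t$. For a parameter $\alpha\in(0,1]$, let $\mu_j$ be the distribution of the route at a uniformly random position in $(0,\alpha]$. Define
\[
R_j:=h_j(\alpha),\qquad A_j:=\frac1\alpha\int_0^\alpha h_j(t)\,dt\le R_j.
\]
The \emph{support} of $j$ is the set of facilities on the routes of $\mu_j$. Each of them is within distance $R_j$ of $j$. A route drawn from $\mu_j$ has expected length $A_j$ for $j$, and it contains facility $i$ with probability at most $y_i/\alpha$.

\subsection{Algorithm}

Process the clients in nondecreasing order of $R_j+A_j$. If $j$ \emph{conflicts} with an earlier center $j'$, assign $j$ to one such center. Otherwise make $j$ a \emph{center} and assign it to itself. We use one of two conflict rules.
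\begin{itemize}
\item \textbf{Rule I} (any metric): $j$ conflicts with $j'$ if their supports intersect.
\item \textbf{Rule II} (Euclidean metrics): $j$ conflicts with $j'$ if $d(j,j')^2\le R_j^2+R_jR_{j'}+R_{j'}^2$.
\end{itemize}
Each center $j'$ draws a route from $\mu_{j'}$ and opens its facilities. All clients assigned to $j'$ use this route.

\subsection{Analysis}

Set $(m,a):=(1,1)$ for Rule~I and $(m,a):=(2,\sqrt3/2)$ for Rule~II.

\begin{lemma}\label{lem:round}
Each facility $i$ lies in the supports of at most $m$ centers, and so it is opened with probability at most $my_i/\alpha$. The expected route length of each client $j$ is at most $(1+a)R_j+aA_j$.
\end{lemma}
\begin{proof}
For Rule~I, the supports of the centers are disjoint. For Rule~II, suppose that $i$ lies in the supports of three centers, and place $i$ at the origin. Among any three vectors there are two, say $v$ and $v'$, with $\langle v,v'\rangle\ge-\frac12\|v\|\|v'\|$. This is clear if one vector is zero. Otherwise it follows because the sum of the three normalized vectors has nonnegative squared norm. The corresponding centers $j$ and $j'$ satisfy
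\[
d(j,j')^2\le\|v\|^2+\|v\|\|v'\|+\|v'\|^2\le R_j^2+R_jR_{j'}+R_{j'}^2.
\]
They therefore conflict, which is a contradiction.

Now let $j$ be assigned to $j'$, possibly with $j'=j$. Write $R,A$ for the values of $j$ and $R',A'$ for those of $j'$, so that $R'+A'\le R+A$. The expected route length of $j$ is at most $d(j,j')+A'$. Under Rule~I, this is at most $R+R'+A'\le2R+A$.

Under Rule~II, it is at most $\psi(R')+A'$, where $\psi(z):=\sqrt{R^2+Rz+z^2}$. For $z\ge0$, the function $\psi$ is convex and nondecreasing, with slope at most $1$. We have $A'\le\min\{R',R+A-R'\}$. The function $\psi(z)+\min\{z,R+A-z\}$ is maximized at $z^*:=(R+A)/2\le R$. Since $\psi(0)=R$ and $\psi(R)=\sqrt3R$, convexity gives $\psi(z^*)\le R+(\sqrt3-1)z^*$. Hence
\[
\psi(R')+A'\le R+\sqrt3\,z^*=\Bigl(1+\frac{\sqrt3}2\Bigr)R+\frac{\sqrt3}2A.\qedhere
\]
\end{proof}

Let $h:=\sum_jh_j$ and $\Gamma(\alpha):=\int_0^\alpha h(t)\,dt$, so that $\Gamma(1)=\CLP$. By Lemma~\ref{lem:round}, the expected total cost is at most
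\begin{equation}\label{eq:B}
B(\alpha):=\frac{m\FLP}\alpha+(1+a)h(\alpha)+\frac{a\,\Gamma(\alpha)}\alpha.
\end{equation}
This bound charges every center separately for the facilities it opens, and it charges $d(j,j')+\len(j',P)$ to a client $j$ whose center $j'$ chooses $P$. It can therefore be achieved deterministically: each center chooses the route of $\mu_{j'}$ that minimizes its own part of the bound.

\begin{lemma}\label{lem:average}
Let $\theta:=a/(1+a)$ and $\alpha_0\in(0,1)$. Draw $\alpha$ from $[\alpha_0,1]$ with density proportional to $\alpha^\theta$. Then
\[
\E[B(\alpha)]\le\frac{1+2a}{1-\alpha_0^{1+\theta}}\left(\frac{m\,(1-\alpha_0^\theta)}a\,\FLP+\CLP\right).
\]
\end{lemma}
\begin{proof}
The density is $(1+\theta)\alpha^\theta/(1-\alpha_0^{1+\theta})$. For the opening cost, $\int_{\alpha_0}^1\alpha^{\theta-1}d\alpha=(1-\alpha_0^\theta)/\theta$. For the connection cost, $(1+a)\theta=a$ gives
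\[
\int_{\alpha_0}^1\alpha^\theta\Bigl((1+a)h(\alpha)+\frac{a\,\Gamma(\alpha)}\alpha\Bigr)d\alpha
=(1+a)\bigl[\alpha^\theta\Gamma(\alpha)\bigr]_{\alpha_0}^1\le(1+a)\CLP.
\]
It remains to use $(1+\theta)(1+a)=1+2a$ and $(1+\theta)/\theta=(1+2a)/a$.
\end{proof}

\subsection{Combining the Two Rules}

\begin{proof}[Proof of Theorem~\ref{thm:euclidean}]
Run both rules for every multiple $\alpha$ of $10^{-5}$ in $[1/25,1]$, and return the cheapest solution. The functions $h(\alpha)$ and $\Gamma(\alpha)/\alpha$ are nondecreasing. Thus rounding any $\alpha\ge1/25$ down to this grid does not increase the last two terms of~\eqref{eq:B}, and it increases the first by a factor of at most $1.00025$.

For Rule~I take $\alpha_0=1/25$. The coefficients of $\FLP$ and $\CLP$ in Lemma~\ref{lem:average} are $2.4/0.992<2.41936$ and $3/0.992<3.025$. For Rule~II take $\alpha_0=1/20$. Here $\theta=2\sqrt3-3$ and $0.24899<\alpha_0^\theta<0.249$, so the coefficients are less than $4.7983$ and $2.767$. After accounting for the grid, the returned solution costs at most
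\[
\min\{2.42\,\FLP+3.025\,\CLP,\ \ 4.8\,\FLP+2.767\,\CLP\}.
\]
Averaging the two expressions with weights $0.77$ and $0.23$ bounds the minimum by $2.968(\FLP+\CLP)$. The remaining slack below $2.97$ absorbs the error from computing distances with finite precision.
\end{proof}

Rule~I also gives the bicriteria algorithm mentioned after Theorem~\ref{thm:bicriteria}.

\begin{corollary}\label{cor:budget}
For every $\beta>1$, there is a randomized polynomial-time algorithm for metric $L$-level $k$-median that opens at most $\beta k_\ell$ facilities on each level $\ell$ in expectation, and has expected cost at most $3\beta/(\beta-1)$ times the optimum.
\end{corollary}
\begin{proof}
Solve~\eqref{lp} with zero opening costs and the additional constraints $\sum_{i\in F_\ell}y_i\le k_\ell$. Apply Rule~I with $\alpha=1/\beta$. By Lemma~\ref{lem:round}, facility $i$ is opened with probability at most $\beta y_i$, and the expected connection cost is at most $3h(\alpha)\le3\CLP/(1-\alpha)$.
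\end{proof}

\section{Power Costs}\label{sec:power}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
For the algorithm, replace $\len(j,P)$ by $\len(j,P)^p$ in~\eqref{lp} and in the definition of $h_j$. For fixed $L$ there are polynomially many routes, so the LP can be solved directly. Apply Rule~I. The support of $j$ now lies within distance $R_j^{1/p}$ of $j$. If $j$ is assigned to $j'$ and $j'$ opens $P$, convexity gives
\[
\len(j,P)^p\le\bigl(R_j^{1/p}+R_{j'}^{1/p}+\len(j',P)\bigr)^p\le3^{p-1}\bigl(R_j+R_{j'}+\len(j',P)^p\bigr).
\]
The expectation of the right-hand side is at most $3^{p-1}(2R_j+A_j)$. The calculation in Lemma~\ref{lem:average}, with $m=a=1$, then bounds the expected total cost by $3\FLP+3^p\CLP/(1-\alpha_0^{3/2})$. A small enough $\alpha_0$ and a fine enough grid give the ratio $3^p+\varepsilon$.

For the lower bound, use the parameters~\eqref{eq:params}, but with $f_v:=L^{p-1}n_v/M$. If there is an exact cover, the optimum is at most $(1+1/M)L^p|C|$. Suppose instead that the system is $\eta$-Poisson, and consider a solution of load $\beta L$. Let $c:=p\,3^{p-1}$, so that $z^p\ge3^p-c(3-z)$ for all $z\ge0$. Apply this inequality to the route length of each client divided by $L$, and use~\eqref{eq:length}. The total cost divided by $L^p|C|$ is at least
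\[
\frac\beta M+3^p-\frac{c\,(3+4\sqrt{2\beta})}M\ \ge\ 3^p-\frac{3c+8c^2}M.
\]
The ratio between the two cases tends to $3^p$ as $M$ grows. Adding free levels, as in the proof of Theorem~\ref{thm:main}, extends the bound to all larger $L$.
\end{proof}

\end{document}
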